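\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bo}{\partial M}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\title[Ray transforms and rigidity with a small aperture]{Geodesic ray transforms and boundary rigidity with an arbitrarily small aperture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
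We prove the support theorem of Helgason and Strichartz for the geodesic ray transform of an arbitrary smooth metric, along geodesics without conjugate points. It holds for tensor fields of every order and in every dimension $n\ge2$. In particular, the transform is locally injective at any boundary point with one strictly convex direction, and only rays close to that direction are needed. On a simple manifold, the rays issued from any open piece of the boundary determine a smooth field with a known boundary jet, modulo potential fields.

With the same partial data and known boundary jets, we obtain uniqueness for smooth connections, deformation rigidity for smooth simple metrics, and boundary rigidity of analytic simple metrics among smooth ones.
\end{abstract}

\maketitle

\section{Introduction and main results}

The arrival times of waves carry information about the medium they have crossed. When the medium is a compact Riemannian manifold $(M,g)$ with boundary, the first arrivals are the distances $d_g(x,x')$ between boundary points. The \emph{boundary rigidity problem} asks whether these determine $g$ up to a diffeomorphism fixing $\bo$. Michel \cite{Mi} conjectured that they do if $(M,g)$ is \emph{simple}, that is, non-trapping, without conjugate points, and with strictly convex boundary. This is known for surfaces \cite{PU}.

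The linearization of the problem is the \emph{geodesic ray transform}
\[
If(\gamma)=\int f(\gamma(t),\dot\gamma(t))\,dt .
\]
Here a symmetric tensor field $f$ of order $m$ is viewed as a function $f(x,v)$ on $TM$ which is a homogeneous polynomial of degree $m$ in $v$. Perturbations of a metric correspond to $m=2$, and those of an isotropic speed to $m=0$. If $X$ is the geodesic vector field and $p$ is a field of order $m-1$ vanishing on $\bo$, then the \emph{potential} field $Xp$ is in the kernel of $I$. A field of order $-1$ is zero by convention.

In practice only a narrow family of rays is measured. In Euclidean space such a family suffices for uniqueness, by the support theorems of Helgason \cite{He} and Strichartz \cite{St}; see also \cite{HSSW}. For curved rays there have been two main approaches.

The first is analytic microlocal analysis, introduced in this context by Boman and Quinto \cite{BQ}. It gives support theorems for \emph{real analytic} metrics; see Krishnan \cite{K}, Krishnan and Stefanov \cite{KS}, and Mazzucchelli, Salo and Tzou \cite{MST}. One can pass to nearby smooth metrics when every covector is conormal to a measured ray \cite{SU1,SU2}. That condition fails for a narrow family.

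The second is the method of Uhlmann and Vasy \cite{UV}. It applies to smooth metrics in dimension $n\ge3$, near a strictly convex boundary point, and uses rays close to all tangent directions. Stefanov, Uhlmann and Vasy developed it to recover a conformal factor from local travel times \cite{SUV1}, which is our starting point. They later treated tensor fields \cite{SUV2} and general metrics \cite{SUV3}, and connections were treated in \cite{PSUZ}. The global consequences require a strictly convex foliation. Whether simple manifolds have one was asked in \cite{SUV1}, and Lam \cite{La} and Amar \cite{Am} have shown that they need not. For surfaces, local rigidity near a convex boundary is the subject of a preprint of Alexakis and Lassas \cite{AL}.

We show that the linear problem requires neither analyticity nor ellipticity. Throughout, $n\ge2$, $m\ge0$, and all objects are $C^\infty$ unless stated otherwise. A \emph{chord} is a geodesic segment which meets $\bo$ exactly at its endpoints.

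\begin{theorem}\label{thm_local}
Let $x_0\in\bo$, and let $v_0\in T_{x_0}\bo$ be a unit vector on which the second fundamental form is positive. Let $f$ be a tensor field of order $m$ such that $If=0$ on all chords with initial unit vector in some neighborhood of $(x_0,v_0)$. Then $f=Xp$ in $M$ near $x_0$, with $p=0$ on $\bo$. In particular, $f=0$ near $x_0$ if $m=0$.
\end{theorem}

The other principal curvatures may be negative. This theorem follows from a support theorem, for which no metric is needed. Let $N$ be a manifold without boundary with a torsion-free connection. We identify a non-constant geodesic segment $\gamma:[0,1]\to N$ with $\dot\gamma(0)\in TN$. We allow $f$ to take values in a vector bundle with an arbitrary connection, and then $If$ is defined using parallel transport.

\begin{theorem}\label{thm_support}
Let $\cA$ be a connected open set of geodesic segments without conjugate points. Let $f$ be a tensor field of order $m$ whose support contains no endpoint of a segment in $\cA$, and is disjoint from at least one segment in $\cA$. Assume that $If=0$ on $\cA$.

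If $m=0$, then $f=0$ on the union of the segments in $\cA$. For any $m$, and any embedded $\gamma\in\cA$, we have $f=Xp$ in a neighborhood of $\gamma$, with $p=0$ near its endpoints.
\end{theorem}

This includes, for example, timelike geodesics of a Lorentzian metric. The corresponding statement for integrals with a general smooth positive weight is false, even for lines in the plane, by an example of Boman \cite{Bo}.

Our global results use sources on an arbitrarily small part of the boundary. A field is \emph{flat} at $\bo$ if it vanishes there to infinite order.

\begin{theorem}\label{thm_partial}
Let $(M,g)$ be simple, and let $\Gamma\subset\bo$ be open and non-empty. Let $f$ be a tensor field of order $m$, possibly bundle valued, which is flat at $\bo$. If $If=0$ on all chords issued from $\Gamma$, then $f=Xp$ in $M$, with $p$ flat at $\bo$.
\end{theorem}

To our knowledge this is new even for functions. The energy methods behind the results of Mukhometov \cite{Mu} for $m=0$, and of Paternain, Salo and Uhlmann \cite{PSU} for $n=2$, use all chords. We also obtain three non-linear results.

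\begin{theorem}\label{thm_nonlinear}
Let $(M,g)$ be simple, and let $\Gamma\subset\bo$ be open and non-empty.

(a) Let two connections on a vector bundle over $M$ have the same jet at $\bo$, and the same parallel transport along chords issued from $\Gamma$. Then they differ by a gauge transformation equal to the identity on $\bo$.

(b) Let $g_s$, $0\le s\le1$, be a smooth family of simple metrics with $g_0=g$ and with the same jet at $\bo$. If $d_{g_s}=d_g$ on $\Gamma\times\bo$, then $\psi_s^*g_s=g$ for a smooth family of diffeomorphisms fixing $\bo$.

(c) Let $M$ be a smooth domain in a real analytic Riemannian manifold with metric $g$. Let $\tilde g$ be a smooth simple metric on $M$ with the same jet at $\bo$ as $g$. If $d_{\tilde g}=d_g$ on $\Gamma\times\bo$, then $\tilde g=\psi^*g$ for a diffeomorphism fixing $\bo$.
\end{theorem}

In (c), $\tilde g$ need not be close to $g$. We do not prove (c) for two arbitrary smooth metrics, so Michel's conjecture is not settled here; see Remark~\ref{rem_end}.

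The proofs rest on the fact that the coefficients of $X$ are polynomials in $v$, whatever their regularity in $x$. We first show that a suitable solution of $Xu=f$ is analytic in $v$. We then continue it to a neighborhood of a whole complex projective line of directions, which forces it to be a polynomial.

Several ingredients have precedents. Carleman weights in the vertical frequency were introduced by Paternain and Salo \cite{PS} in negative curvature. For $n=2$ the complex directions form the transport twistor space studied by Bohr and Paternain \cite{BP}. For $n\ge3$ they form an abstract CR manifold similar to that of LeBrun \cite{Le}, on which we cannot assume that non-constant CR functions exist. The continuation is modeled on the propagation theorem of Hanges and Treves \cite{HT} and on Kashiwara's watermelon theorem, and our maximum principle is of the type used by Hill and Nacinovich \cite{HN}.

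In Section~\ref{sec_2} we state two local propositions about the transport equation. They are proved in Sections~\ref{sec_3} and~\ref{sec_4}. The linear theorems are deduced in Section~\ref{sec_5}, and Theorem~\ref{thm_nonlinear} in Section~\ref{sec_6}.

\section{Reducing the problem to a transport equation}\label{sec_2}

Let $\phi_t$ be the geodesic flow on $TN$. In coordinates and a local trivialization of the bundle, which we may take to be complex,
\[
X=v^i\pa_{x^i}-\Gamma^i_{jk}(x)v^jv^k\pa_{v^i}+A_i(x)v^i .
\]
Let $f$ and $\cA$ be as in Theorem~\ref{thm_support}. For $\gamma\in\cA$, solve $Xu=f$ along $\gamma$ and its neighbors, with $u=0$ near $\dot\gamma(0)$. This gives a smooth germ $u$ at each $\dot\gamma(t)$, which we call the \emph{primitive} of $f$. The germs for nearby $(\gamma,t)$ are germs of one function. By uniqueness, $u$ is homogeneous of degree $m-1$ in $v$. The hypothesis $If=0$ says that $u=0$ near $\dot\gamma(1)$.

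We say that $u$ is \emph{polynomial} at $(x,v)$ if it agrees near that point with a tensor field $p$ of order $m-1$. In that case $f=Xp$ near $x$. Theorem~\ref{thm_support} is therefore a consequence of the following statement.

\begin{proposition}\label{pr_main}
The primitive is polynomial at $\dot\gamma(t)$ for all $\gamma\in\cA$ and $t\in[0,1]$.
\end{proposition}

A function on an open subset of $\R^n\times\Cx^k$ is \emph{fiber holomorphic} if it is smooth, and holomorphic in the second variable. A function of real $(x,v)$ is \emph{fiber analytic} at a point if it has a fiber holomorphic extension near that point. This notion is invariant under smooth changes of coordinates in $x$, since they act linearly on $v$.

\begin{proposition}\label{pr_A}
Let $\gamma$ be a geodesic, and let $u$ be smooth and homogeneous of integer degree near $\dot\gamma(0)$. Assume that $Xu$ is fiber analytic at $\dot\gamma(0)$, and that $u$ is fiber analytic at $\dot\gamma(t)$ for all small $t\ne0$. Then $u$ is fiber analytic at $\dot\gamma(0)$.
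\end{proposition}

\begin{proposition}\label{pr_B}
Let $u$ be homogeneous of degree $m-1$ and fiber analytic at $(x_0,v_0)$, $v_0\neq0$, and let $Xu$ be a tensor field. Let $\rho(x_0)=0$, $d\rho(x_0)\ne0$ and $d\rho(v_0)=0$. If $u(x,\cdot)$ is a polynomial whenever $\rho(x)<0$, then $u$ is polynomial at $(x_0,v_0)$.
\end{proposition}

Both are proved in slope coordinates. Put $d=n-1$, $x=(t,y)\in\R\times\R^d$ and $v=v^0(1,q)$. If $u$ is homogeneous of degree $j$, the restriction of $Xu=f$ to $v^0=1$ reads
\begin{equation}\label{eq}
(\sX+a)u=f,\qquad \sX=\pa_t+q\cdot\pa_y+F(x,q)\cdot\pa_q ,
\end{equation}
where $F^i=q^i\Gamma^0(v,v)-\Gamma^i(v,v)$ and $a=A(v)-j\Gamma^0(v,v)$. We only use that $F$ is real, and that $F$ and the matrix $a$ are polynomials of degree at most three in $q$, with coefficients smooth in $x$.

\section{Analyticity in the fibers}\label{sec_3}

\subsection{A Carleman estimate}
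Put $\sX_0=\pa_t+q\cdot\pa_y$ and $\omega=|y-tq|^2+|q|^2$, so that $\sX_0\omega=0$. For parameters $T,\mu\ge1$ let
\[
Q_r=\{|t|<1,\ \omega<r^2\},\qquad \varphi=t^2/16-T\omega,\qquad \Lambda=(\mu^2-\Delta_q)^{1/2}.
\]
Call \eqref{eq} \emph{$\eps$-flat} if the coefficients of the polynomials $F$ and $a$ have $C^{j_0}$ norm at most $\eps$ on $\{|t|\le1,\ |y|\le10\}$. Here $j_0$ is a large integer depending only on $n$.

\begin{lemma}\label{lem_carl}
For each $T$ there is $\eps>0$ such that, if \eqref{eq} is $\eps$-flat, $k$ is a large even integer and $\mu\ge k$, then
\[
\|\Lambda^k(e^{k\varphi}u)\|_{L^2}\le\|\Lambda^k(e^{k\varphi}(\sX+a)u)\|_{L^2},\qquad u\in C_0^\infty(Q_2).
\]
\end{lemma}

\begin{proof}
Let $(\xi,\eta)$ be dual to $(y,q)$, and write $\Lambda$ also for $(\mu^2+|\eta|^2)^{1/2}$. Let $\Psi^j$ denote the pseudodifferential operators in $q$, depending on $(t,y)$, whose symbols satisfy $|\pa_{t,y,q}^\alpha\pa_\eta^\beta\sigma|\le C\Lambda^{j-|\beta|}$ uniformly in $k$ and $\mu$. The usual calculus holds uniformly \cite[Chapter~18]{H}, and we use only finitely many seminorms. Since $k\le\Lambda$, we have $k\Psi^{j-1}\subset\Psi^j$. Constants may depend on $T$.

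Put $u'=e^{k\varphi}u$ and $w=\Lambda^ku'$. Then
\[
e^{k\varphi}\sX u=\big(\sX_0-kt/8+F\cdot\pa_q+kT\,F\cdot\pa_q\omega\big)u'.
\]
On the Fourier side $\sX_0=\pa_t-\xi\cdot\pa_\eta$. Hence $\Lambda^k(\sX_0-kt/8)u'=(\sX_0-kb)w$, where $b$ is the Fourier multiplier $b=t/8-\xi\cdot\eta/\Lambda^2$. For $|t|\le1$,
\begin{equation}\label{pos}
[\sX_0,b]=\frac18+\frac{|\xi|^2}{\Lambda^2}-2\Big(\frac t8-b\Big)^2\ge\frac1{16}+\frac{|\xi|^2}{\Lambda^2}-4b^2 .
\end{equation}

For a coefficient $c$ which is a polynomial of degree at most four in $q$, Leibniz' formula gives
\[
\Lambda^k(cu')=\sum_{|\alpha|\le4}\frac1{\alpha!}(D_q^\alpha c)\,s_\alpha(D_q)w,\qquad s_\alpha=\Lambda^{-k}\pa_\eta^\alpha\Lambda^k,
\]
and $s_\alpha(D_q)\in k^{|\alpha|}\Psi^{-|\alpha|}$. As $k$ is even, $s_\alpha(D_q)w$ is a differential operator applied to $u'$, and is supported in $Q_2$. We may therefore cut off $D_q^\alpha c$ outside a neighborhood of $Q_2$. It follows that $\|\Lambda^k(au')\|\le C\|w\|$ and
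\[
\Lambda^k(e^{k\varphi}\sX u)=Pw,\qquad P=\sX_0+F\cdot\pa_q-kb+kR,
\]
with $R\in\eps\Psi^0$ scalar.

Write $P=S-kB$, with $S$ skew-symmetric and $B$ symmetric. Then $S=\sX_0+F\cdot\pa_q+kR_1$ and $B=b+R_2$, with $R_1,R_2\in\eps\Psi^0$. Thus $S-\sX_0\in\eps\Psi^1$, while $b-t/8\in\sum_j\Psi^{-1}D_{y_j}$. Therefore
\[
[S,B]-[\sX_0,b]\in\eps\Psi^0+\sum_j\eps\Psi^{-1}D_{y_j}.
\]
By \eqref{pos},
\begin{align*}
\|Pw\|^2&=\|Sw\|^2+k^2\|Bw\|^2+k\langle[S,B]w,w\rangle\\
&\ge k^2\|Bw\|^2-4k\|bw\|^2+k\big(\tfrac1{16}-C\eps\big)\big(\|w\|^2+\|\Lambda^{-1}D_yw\|^2\big).
\end{align*}
Since $\|bw\|^2\le2\|Bw\|^2+C\eps^2\|w\|^2$, we get $\|Pw\|^2\ge k\|w\|^2/32$ for small $\eps$ and $k\ge8$. For large $k$ this absorbs the term containing $a$.
\end{proof}

We convert this into an estimate for
\[
[u]_r=\max_{|\alpha|\le k}\mu^{-|\alpha|}\|\pa_q^\alpha u\|_{L^2(Q_r)} .
\]

\begin{lemma}\label{lem_scale}
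There are $\eps,r\in(0,1]$ and $C_0,C_1\ge1$ such that the following holds for large even $k$ and $\mu=C_0k$. If $u\in C^\infty(\overline{Q_2})$ vanishes near $t=\pm1$ and solves an $\eps$-flat equation \eqref{eq}, then
\[
[u]_r\le C_1^k[f]_2+4^{-k}[u]_2 .
\]
\end{lemma}

\begin{proof}
For $u'\in C_0^\infty(Q_2)$ we have $[u']_2\le\mu^{-k}\|\Lambda^ku'\|\le n^{k/2}[u']_2$. Multiplication by a function $c$ with $|\pa_q^\alpha c|\le K\mu^{|\alpha|}$ for $|\alpha|\le k$ increases $[\,\cdot\,]_r$ by a factor at most $2^kK$.

Let $\chi$ be a function of $(y-tq,q)$, equal to $1$ for $\omega\le1$ and supported in $\omega<4$, with $|\pa^\alpha\chi|\le(Ck)^{|\alpha|}$ for $|\alpha|\le k+1$; see \cite[Section~1.4]{H}. If $C_0$ is large, depending on $T$, Cauchy's inequalities give
\[
|\pa_q^\alpha e^{\pm k\varphi}|\le e^{\pm k\varphi+k}\mu^{|\alpha|}\quad\text{in }Q_2,\qquad|\alpha|\le k .
\]
Put $r=T^{-1/2}$. Then $\varphi\ge-1$ in $Q_r$, $\varphi\le1$ in $Q_2$, and $\varphi\le1-T$ on the support of $\sX\chi$. Lemma~\ref{lem_carl}, applied to $\chi u$, now gives
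\[
[u]_r\le C_1^k\big([f]_2+e^{-Tk}[u]_2\big),
\]
with $C_1$ depending only on $n$. Choose $T$ with $e^T\ge4C_1$, and then $C_0$ and $\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr_A}}
Choose coordinates in which $\dot\gamma(0)$ corresponds to $x=0$, $q=0$. Dilating $x$ by a large factor, we make the coefficients of $F$ and $a$ as small as we wish in $C^{j_0+1}$ on a fixed bounded set. For small $z\in\R^{2d}$, let $(y_z(t),q_z(t))$, $|t|\le1$, be the trajectory of $\sX$ equal to $z$ at $t=0$. Let $\cT(z,\delta)$ be the union of the trajectories starting within distance $\delta$ of $z$.

Multiply $u$ by a cutoff in $t$ which equals $1$ near $0$ and vanishes near $\pm1$. By hypothesis, the new right-hand side $f$ is fiber analytic on the closure of $\cT(0,\delta_0)$, for some small $\delta_0$.

For $|z|<\delta_0$ let $\delta=\delta(z)=(\delta_0-|z|)/8$, and substitute
\[
y=y_z(t)+\delta y',\qquad q=q_z(t)+\delta q'.
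\]
The equation keeps the form \eqref{eq}, with $F$ replaced by $\delta^{-1}(F(t,y,q)-F(t,y_z,q_z))$. If the initial dilation was large enough, it is $\eps$-flat for all $z$. The new $F$ vanishes at $y'=q'=0$, so $|\sX\omega|\le C\eps\omega$ in the new variables. For small $\eps$, the sets $Q_r$ defined in these variables therefore satisfy
\[
\cT(z,r\delta/2)\subset Q_r\subset Q_2\subset\cT(z,4\delta).
\]

Consider the finite quantity
\[
S_k=\sup_{|z|<\delta_0}\ \max_{|\alpha|\le k}\Big(\frac{\delta(z)}{C_0k}\Big)^{|\alpha|}\|\pa_q^\alpha u\|_{L^2(\cT(z,r\delta(z)/2))}.
\]
If $|z'-z|<4\delta(z)$, then $\delta(z')\ge\delta(z)/2$. So $\cT(z,4\delta(z))$ is covered by a number $C(r)$ of tubes $\cT(z',r\delta(z')/2)$ with such $z'$. The Jacobian of the substitution is the same on both sides of the estimate in Lemma~\ref{lem_scale}. That estimate and the analyticity of $f$ give
\[
S_k\le C^{k+1}+C(r)\,2^k4^{-k}S_k .
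\]
Hence $S_k\le2C^{k+1}$ for large even $k$. Taking $z=0$, we find that $q\mapsto u(\cdot,q)$ extends holomorphically to a polydisc about $0$, with values in $L^2$ of a neighborhood of $x=0$.

It remains to check smoothness in $x$. Let $\hat u(\xi,q)$ be the Fourier transform in $x$ of $u$ times a cutoff in $x$. It is bounded on the polydisc, and is $O(|\xi|^{-\infty})$ for real $q$. By the two constants theorem, applied in each variable, it is $O(|\xi|^{-\infty})$ on a smaller polydisc. \qed

\section{Continuation to complex directions}\label{sec_4}

Now $q=(q_1,q')\in\Cx\times\Cx^{d-1}$, and $\pa_q$ in \eqref{eq} is the holomorphic derivative. If $d=1$, the variable $q'$ is absent. The main result of this section is the following.

\begin{proposition}\label{pr_disc}
For $x$ near $0$, let $f$ be fiber holomorphic in $\{|q_1|<3,\ |q'|<2\}$, and let $u$ be a fiber holomorphic solution of \eqref{eq} in $\{1<|q_1|<3,\ |q'|<2\}$. Assume that $u$ and $f$ vanish for $t<|y|^2$. Then, for $x$ near $0$, $u$ has a fiber holomorphic extension to $\{|q_1|<3,\ |q'|<2\}$.
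\end{proposition}

\subsection{A real second order operator}
Put $Y=\sX+F(x,\Re q)\cdot\pa_{\bar q}$. Fix a point $z_0=(x_0,q_0)$ with $\Im q_0=be$, where $b>0$ and $e\in\R^d\setminus0$. For a constant $\lambda\in\Cx$ define
\[
L=e\cdot\pa_{\bar q}+\lambda Y,\qquad \cL=\bar LL+\nu Y+\vartheta\cdot\pa_{\bar q},\qquad \nu=-b^{-1}\Im\lambda .
\]
The operator $\cL$ is only evaluated at $z_0$. There
\begin{equation}\label{coord}
\begin{gathered}
\cL t=\nu,\qquad \cL y=\lambda e+|\lambda|^2F(x,\Re q)+\nu q,\\
\cL q=\lambda\,e\cdot\pa_qF+|\lambda|^2\bar YF+\nu F .
\end{gathered}
\end{equation}
The first two are real, by the choice of $\nu$. We choose $\vartheta\in\Cx^d$ so that $\cL\bar q=\overline{\cL q}$. Then $\cL z^j$ is real for each real coordinate $z^j$ on $\R^n\times\Cx^d$, and
\begin{equation}\label{chain}
\cL\psi=\psi''(\bar L,L)+\sum_j\pa_j\psi\;\cL z^j .
\end{equation}
Thus $\cL$ is real, and $\cL\psi\le0$ if a real $\psi$ has a local maximum at $z_0$. For fiber holomorphic $u$,
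\begin{equation}\label{Lu}
Lu=\lambda\sX u,\qquad \cL u=(\lambda\bar L+\nu)\sX u .
\end{equation}

\subsection{Local extension}
The next lemma replaces the Hartogs--Levi theorem.

\begin{lemma}\label{lem_H}
Let $r$ be a real smooth function such that, at $z_0$ and for some $\lambda$,
\[
r=0,\qquad e\cdot\pa_qr\ne0,\qquad Lr=0,\qquad\cL r<0 .
\]
Let $f$ be fiber holomorphic near $z_0$. Then every fiber holomorphic solution $u$ of \eqref{eq} in $\{r<0\}$ near $z_0$ extends fiber holomorphically to a neighborhood of $z_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Taylor coefficients.} Note that $\lambda\ne0$. Put $D=e\cdot\pa_q$. Let $\delta(x,q)$ be the signed distance from $0$ to the curve $\{s\in\Cx: r(x,q+se)=0\}$, positive where $r<0$. Near $z_0$ it is a smooth negative multiple of $r$. Hence $L\delta=0$ and $\cL\delta>0$ at $z_0$. It solves $|2D\delta|=1$, so $d\delta$ is constant along the normals to these curves.

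For a small $\delta_1>0$, fixed below, put
\[
s_1=-\delta_1/(2D\delta(z_0)),\qquad z_1=(x_0,q_0-s_1e).
\]
Then $\delta(z_1)=\delta_1$ and $d\delta(z_1)=d\delta(z_0)$. Let $U_k=D^ku/k!$. On a fixed neighborhood of $z_1$, Cauchy's inequalities give
\begin{equation}\label{apriori}
|\pa^\alpha U_k|\le C_{\alpha,\sigma}\,e^{\sigma k}\delta^{-k}\qquad\text{for all $\alpha$ and all $\sigma>0$}.
\end{equation}
We shall improve this by an exponential factor.

Let $h=\delta_1/k$. Let $\sX_j$ and $a_j$ be obtained by applying $D^j/j!$ to the coefficients of $\sX$ and to $a$. The coefficient of $s^{k+3}$ in \eqref{eq} at $(x,q+se)$ is
\[
\sum_{j=0}^3(\sX_j+a_j)U_{k+3-j}=\frac{D^{k+3}f}{(k+3)!},\qquad\text{and}\qquad U_{k+i}=\frac{k!}{(k+i)!}D^iU_k .
\]
Multiplying by $h\delta_1^3$, we obtain a semiclassical differential equation $PU_k=f_k$. For small $\delta_1$, $f_k=O((4\delta_1)^{-k})$ with all derivatives. If the covector $\Theta$ stands for $h\pa_z$, the principal symbol of $P$ is the scalar
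\[
p(z,\Theta)=\Theta(D)^3\,\sX\big(x,q+\delta_1e/\Theta(D);\Theta\big),
\]
where $\sX(x,q;\Theta)=\Theta_t+q\cdot\Theta_y+F(x,q)\cdot\Theta_q$. We also have the equations $h\pa_{\bar q_j}U_k=0$, with symbols $\Theta_{\bar q_j}$.

\emph{Step 2: a positive bracket.} Conjugate by $e^{\varphi/h}$, where
\[
\varphi=\delta_1\log\delta-|z-z_1|^4 .
\]
This amounts to substituting $\Theta=i\xi-d\varphi$, with $\xi$ real. At $z_1$, the equations $\Theta_{\bar q}=0$ give $\Theta_q=-2\pa_q\delta$, and so $\delta_1/\Theta(D)=s_1$. The common zero set of our symbols at $z_1$ is therefore
\[
\Sigma=\{\xi:\ \Theta_{\bar q}=0,\ \sX(z_0;\Theta)=0\},\qquad\Theta=i\xi-d\delta(z_0).
\]
It does not depend on $\delta_1$. It is the affine space obtained by fixing the fiber part $\xi_q$ of $\xi$ and the two numbers $e\cdot\xi_y$ and $\xi_t+\Re q_0\cdot\xi_y$.

For a symbol $\ell(z,\Theta)$, the Poisson bracket after the substitution is
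\begin{equation}\label{br}
\cH:=\frac1{2i}\{\bar\ell,\ell\}=\varphi''(\bar\ell_\Theta,\ell_\Theta)-\Re(\bar\ell_\Theta\cdot\ell_z).
\end{equation}
If $\ell$ is a combination of our symbols with variable coefficients, only the values of the coefficients enter $\cH$ on $\Sigma$. We claim that for small $\delta_1$ there is a combination
\begin{equation}\label{claim}
\ell=\lambda'p+\beta(\xi_y)\cdot\Theta_{\bar q}\qquad\text{with}\qquad\cH\ge c\langle\xi\rangle^2\ \text{ on }\Sigma,
\end{equation}
where $\lambda'$ is constant, $\beta$ is affine and $c>0$.

Consider first the limiting problem, at the point $z_0$ with the weight $\delta$, and let
\[
\ell^0=\Theta(L)+\zeta\cdot\Theta_{\bar q},\qquad\zeta\cdot\pa_{\bar q}\delta=0 .
\]
If $\zeta=0$, then on $\Sigma$ we have $\bar\ell^0_\Theta\cdot\ell^0_z=\sum\Theta_j\bar LLz^j=\sum\Theta_j\cL z^j$. Since $\cL z^j$ is real, \eqref{chain} shows that $\cH=\cL\delta$. On $\Sigma$ we also have $\pa_q\sX(z_0;\Theta)=i\xi_y+O(1)$. For general $\zeta$ this gives
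\[
\cH=\cL\delta-\Re(i\lambda\,\bar\zeta\cdot\xi_y)+O(|\zeta|+|\zeta|^2).
\]
Let $\pi$ be the orthogonal projection of $\Cx^d$ with kernel $\Cx\,\pa_q\delta$. Take $\zeta=-\tau\pi(i\lambda\xi_y)$ with $\tau>0$ small. Then $\cH\ge c(1+|\pi\xi_y|^2)$. The map $\xi_y\mapsto(\pi\xi_y,e\cdot\xi_y)$ is injective, because $e\cdot\pa_q\delta\ne0$. Hence $\cH\ge c\langle\xi\rangle^2$ on $\Sigma$.

Return to $z_1$. Freeze the coefficient of $\Theta_{\bar q}$ in $\ell^0$ at $z_0$, and replace $\sX(z;\Theta)$ by $p$ divided by the constant value of $\Theta(D)^3$ on $\Sigma$. On $\Sigma$ this leaves $\ell_z$ unchanged, and adds to $\ell_\Theta$ the vector
\[
-\lambda\delta_1\Theta(D)^{-2}(e\cdot\Theta_y+DF\cdot\Theta_q)\,D ,
\]
which is constant on $\Sigma$ and is $O(\delta_1)$. Adding to $\ell$ an $O(\delta_1)$ constant multiple of $\Theta(\bar D)$, we restore the condition $d\delta(\ell_\Theta)=0$. Now $\varphi''=\delta''-\delta_1^{-1}d\delta\otimes d\delta$ at $z_1$, and the second term does not contribute to \eqref{br}. Thus $\cH$ differs from its limiting value by $O(\delta_1\langle\xi\rangle^2)$. This proves \eqref{claim}, and we fix $\delta_1$.

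\emph{Step 3: the estimate.} Let $\mathsf m=\langle\xi_x\rangle\langle\xi_q\rangle^4$. The symbols $p$ and $\ell$ are in the semiclassical class $S(\mathsf m)$, and $\cH$ is a polynomial of degree at most two in $\xi_x$. By \eqref{claim}, we have $\cH\ge c\,\mathsf m^2$ at $z_1$ whenever $\xi_q$ is close to its value on $\Sigma$ and the distance from $\xi$ to $\Sigma$ is a small multiple of $\langle\xi_x\rangle$. For all other $\xi$,
\[
\mathsf e:=|p|^2+\mathsf m^2\langle\xi_q\rangle^{-2}|\Theta_{\bar q}|^2\ge c\,\mathsf m^2 .
\]
So $2\cH+K\mathsf e\ge c\,\mathsf m^2$ at $z_1$ for a large $K$. This persists for $z$ near $z_1$, uniformly in $\xi$.

Let $\mathsf P$ and $\mathsf Q_j$ be the conjugates of $P$ and $h\pa_{\bar q_j}$, and let $\mathsf L=\lambda'\mathsf P+\beta(hD_y)\cdot\mathsf Q$. The principal symbol of $h^{-1}[\mathsf L^*,\mathsf L]$ is $2\cH$. G\aa rding's inequality \cite[Section~4.7]{Z}, applied after composing on both sides with $\mathsf m(hD_z)^{-1}$, gives
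\[
c\|w\|^2\le h^{-1}\|\mathsf Lw\|^2+K\|\mathsf Pw\|^2+K\sum_j\|\mathsf Q_jw\|_{H^4}^2
\]
for small $h$ and all smooth $w$ supported near $z_1$.

Take $w=\chi e^{\varphi/h}U_k$, where $\chi$ is a cutoff equal to $1$ near $z_1$, with $\delta\le2\delta_1$ on its support. We have $e^{\varphi/h}=\delta^ke^{-|z-z_1|^4/h}$. By \eqref{apriori} and the bound on $f_k$, the functions $\mathsf Pw$ and $\mathsf Q_jw$ are exponentially small in $k$, with their derivatives. Hence so is $\|w\|$. On a small ball about $z_1$ we conclude that, for some $\sigma>0$,
\[
\|U_k\|_{L^2}\le Ce^{-3\sigma k}\delta_1^{-k},\qquad\|U_k\|_{H^{2j}}\le C_je^{\sigma k}\delta_1^{-k}\quad\text{for all }j,
\]
the second bound coming from \eqref{apriori}. By interpolation, $\|U_k\|_{H^j}\le C_je^{-\sigma k}\delta_1^{-k}$. The series $u(x,q+se)=\sum U_k(x,q)s^k$ therefore converges in $C^\infty$ for $(x,q)$ near $z_1$ and $|s|<e^\sigma\delta_1$. As $|s_1|=\delta_1$, it gives the extension.
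\end{proof}

\subsection{A barrier}
Let $|q_1|\le2$ and $b=\Im q_1>0$. At each such point we use $e=b^{-1}\Im q$, so that $e=(1,e')$. For $0<\kappa\le1$ define
\begin{gather*}
r=t-\eps c(q),\qquad c(q)=c_1(\Re q)+c_2(\Im q),\\
c_1=(\Re q_1+3)^2-100|\Re q'|^2,\qquad c_2=\kappa\log(b/2)-10^6|\Im q'|^2/b^2 .
\end{gather*}
Then $c\le25$, and $c$ is strictly increasing in $b$. Where $c\ge0$ we have $|\Re q'|\le1/2$ and $|e'|\le1/200$, and in particular $|q'|<1$. On that set $\pa^jc_2=O(b^{-j})$ for $j=1,2$, and
\begin{equation}\label{cder}
e\cdot\pa c_1\ge1,\quad c_1''(e,e)\ge1,\quad e\cdot\pa c_2=\kappa/b,\quad c_2''(e,e)=-\kappa/b^2 .
\end{equation}

\begin{lemma}\label{lem_bar}
Let $\eps$ be small, independently of $\kappa$. At each point with $x$ near $0$ and $c\ge0$, we have $e\cdot\pa_qr\neq0$, and there is $\lambda$ such that
\[
Lr=0,\qquad\cL r\le-\eps W/8,\qquad\theta:=|\lambda|+|\lambda|^2+|\nu|\le C\eps W .
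\]
Here $W=1+\kappa/b^2$, and $C$ is independent of $\kappa$ and $\eps$.
\end{lemma}

\begin{proof}
Since $F$ is real for real $q$,
\[
Y\Re q=F(x,\Re q)+O(b),\qquad Y\Im q=bw+O(b^2),
\]
where $w=\frac12e\cdot\pa_qF(x,\Re q)$ is real. Hence $Yc=O(1)$ and $\Im Yc=O(b)$. By \eqref{cder}, $2e\cdot\pa_{\bar q}c=e\cdot\pa c_1+i\kappa/b\ne0$, and the equation $Lr=0$ has the solution
\[
\lambda=\frac\eps2\,\frac{e\cdot\pa c_1+i\kappa/b}{1-\eps Yc}.
\]
It follows that $\nu=-\eps\kappa/(2b^2)+O(\eps^2W)$ and $\theta=O(\eps W)$.

Next, $L\Re q=e/2+O(|\lambda|)$ and $L\Im q=ie/2+\lambda bw+O(|\lambda|b^2)$. Using $\Im\lambda=-b\nu$, we get
\begin{align*}
\Re(\bar L\Re q\otimes L\Re q)&=\tfrac14e\otimes e+O(\theta),\\
\Re(\bar L\Im q\otimes L\Im q)&=\tfrac14e\otimes e+O(\theta b^2).
\end{align*}
The functions $\pa_qF$, $\bar YF$ and $F$ are real for real $q$. So \eqref{coord} gives $\cL\Re q=O(\theta)$ and $\cL\Im q=O(\theta b)$. By \eqref{chain},
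\[
\cL c=\tfrac14\big(c_1''(e,e)-\kappa/b^2\big)+O(\theta).
\]
Therefore $\cL r=\nu-\eps\cL c\le-\eps W/4+O(\eps^2W)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr_disc}}
Extend $u$ by zero to all $q$ when $t<|y|^2$. We work in
\[
\mathcal R=\{x\text{ near }0,\ |q_1|\le2,\ \Im q_1>0,\ |q'|<1\}.
\]
Fix $\eps$ so small that Lemma~\ref{lem_bar} applies and that the sets
\[
K_s=\{(x,q)\in\mathcal R:\ |y|^2\le t\le\eps c(q)-s\},\qquad s\ge0,
\]
are compact. This choice is independent of $\kappa$.

\emph{Step 1: extension to $\mathcal R\cap\{r<0\}$.} Increasing $\Im q_1$ decreases $r$, and leads into the annulus $|q_1|>1$, where $u$ is given. Hence a fiber holomorphic extension to $\mathcal R\cap\{r<-s\}$ is unique if it exists. It is obtained by analytic continuation down these vertical segments, and it solves \eqref{eq}.

For $s\ge25\eps$ the extension exists, and is zero. Let $s_*$ be the smallest $s\ge0$ for which it exists, and suppose that $s_*>0$. Consider a point of $K_{s_*}$ where $r=-s_*$. If $|q_1|>1$, then $u$ is already defined near it. Otherwise $u$ extends to a neighborhood of it, by Lemmas~\ref{lem_H} and~\ref{lem_bar}. These local extensions are compatible, since the vertical segments are transversal to the level sets of $r$. By compactness they cover $K_s\cap\{r\ge-s_*\}$ for some $s<s_*$. This is a contradiction, so $s_*=0$.

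\emph{Step 2: a bound independent of $\kappa$.} For $s,\sigma>0$, the function
\[
G=\log(1+|u|^2)-C_2r+\sigma\log(-r-s)
\]
attains its maximum on $K_s\cap\{r<-s\}$, if that set is not empty. Suppose that the maximum is at a point with $|q_1|<2$ and $t>|y|^2$. Take $L$ and $\cL$ at that point from Lemma~\ref{lem_bar}. From $LG=Lr=0$ we get $L|u|^2=0$. By \eqref{Lu},
\[
|\cL u|=|(\lambda\bar L+\nu)(f-au)|\le C\theta(1+|u|)+C|\lambda||\bar Lu| .
\]
Consequently
\[
\cL|u|^2=2\Re\langle\cL u,u\rangle+|Lu|^2+|\bar Lu|^2\ge-C\theta(1+|u|^2),
\]
and
\[
\cL G\ge-C\theta-C_2\cL r+\sigma\frac{\cL r}{r+s}>0
\]
for a large $C_2$ independent of $\kappa$. This is impossible at a maximum.

The maximum is therefore attained where $|q_1|=2$ or $t=|y|^2$. There $u$ is bounded independently of $\kappa$. Also $-25\eps\le r\le0$ on $K_0$. Letting $\sigma\to0$ and then $s\to0$, we obtain $|u|\le C$ in $\mathcal R\cap\{r<0\}$, uniformly in $\kappa$.

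\emph{Step 3: crossing the real axis.} Let $\kappa\to0$. The domains increase, and their union contains all points with
\[
|x|<\eps/2,\qquad|q_1|<2,\quad\Im q_1>0,\qquad q'\in\R^{d-1},\quad|q'|<1/20 .
\]
By Step~2 and Fatou's theorem, $u$ has a bounded boundary value $u_+$ at real $q_1$, which solves \eqref{eq} in the sense of distributions. The same argument, applied to $\overline{u(x,\bar q)}$, gives a bounded extension to the lower half-disc, with boundary value $u_-$.

The difference $u_+-u_-$ solves the homogeneous equation along the \emph{real} vector field $\sX$. It vanishes for $t<0$ and for $|q_1|>1$. Since $\sX t=1$, it vanishes for all small $x$ and $q'$. Cauchy's theorem on the two half-discs gives
\[
\oint_{|q_1|=3/2}q_1^j\,u(x,q_1,q')\,dq_1=0,\qquad j\ge0,
\]
for almost all small $x$ and small real $q'$. By continuity and analyticity, this holds for all small $x$ and all $|q'|<2$. So the Laurent series of $u$ in $q_1$ has no negative terms, and Cauchy's integral gives the extension. \qed

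\subsection{Proof of Proposition~\ref{pr_B}}\label{sec_B}
Subtract from $u$ the tensor field given by its Taylor polynomial of degree $m-1$ in slope coordinates at $v_0$. We may then assume that $u$ and $f=Xu$ vanish for $\rho<0$. By homogeneity, $u$ extends to a complex conic neighborhood of $\Cx v_0\setminus0$, where it still solves $Xu=f$.

Start from coordinates $x$ centered at $x_0$. Choose linear functions $y=(y_1,y')$ which, together with $d\rho(x_0)$, form a basis, with $y_1(v_0)>0$ and $y'(v_0)=0$. Multiply $y_1$ by a small constant, and then put $t=d\rho(x_0)x+C|x|^2$ with $C$ large. Near $x_0$, the inequality $t<|y|^2$ implies $\rho<0$. In the coordinates $(t,y)$, with $v=(v^0,v^1,v')$, the cone in which $u$ is holomorphic contains
\[
\{v\ne0:\ |v^0|\le|v^1|,\ |v'|\le2|v^1|\}.
\]

Proposition~\ref{pr_disc} extends $u$ to $\{|v^1|<3|v^0|,\ |v'|<2|v^0|\}$, for $x$ near $x_0$. The two cones cover $\{v'=0\}\setminus0$. Thus $\pa_{v'}^\alpha u|_{v'=0}$ is holomorphic on $\Cx^2\setminus0$, and homogeneous of degree $m-1-|\alpha|$. It is a polynomial, and it vanishes if $|\alpha|\ge m$. Hence $u(x,\cdot)$ is a polynomial. \qed

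\section{Proof of Theorems~\ref{thm_local}--\ref{thm_partial}}\label{sec_5}

\begin{proof}[Proof of Proposition~\ref{pr_main} and Theorem~\ref{thm_support}]
Let $\mathcal G$ be the set of $\gamma\in\cA$ for which $u$ is polynomial at every $\dot\gamma(t)$. It is open, and it contains the segments missing $\supp f$. Suppose that $\mathcal G\ne\cA$. Since $\cA$ is connected, there is an open coordinate ball $B\subset\mathcal G$ with a boundary point $\gamma_0\in\cA\setminus\mathcal G$. The set of $t$ for which $u$ is not polynomial at $\dot\gamma_0(t)$ is compact in $(0,1)$. Let $t_0$ and $t_1$ be its first and last points.

\emph{Step 1: $t_0=t_1$.} Let $V_t\subset T_{\gamma_0}\cA$ be the $n$-dimensional space of Jacobi fields vanishing at $t$. We claim that $V_{t_0}$ is tangent to $\pa B$.

If not, the boundary of $\phi_{t_0}(B)$ is transversal to the fiber at $\dot\gamma_0(t_0)$. In a suitable product neighborhood $U\times V$ of that point, the fibers of $\phi_{t_0}(B)$ are then connected, and contain a fixed open subset of $V$. On $\phi_{t_0}(B)$, the function $u$ therefore agrees with a single tensor field $p$ defined in $U$. Thus $Xp=f$ in $U$, and $X(u-p)=0$ in $U\times V$.

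Take $t<t_0$ close to $t_0$. Near $\dot\gamma_0(t)$, the difference $u-p$ is polynomial. It vanishes on $\phi_t(B)$, whose boundary is still transversal to the fibers. Hence $u=p$ near $\dot\gamma_0(t)$, and by the transport equation also near $\dot\gamma_0(t_0)$. This contradicts the choice of $t_0$, and proves the claim.

In the same way, $V_{t_1}$ is tangent to $\pa B$. If $t_0\ne t_1$, the absence of conjugate points gives $V_{t_0}\oplus V_{t_1}=T_{\gamma_0}\cA$, which is impossible.

\emph{Step 2: analyticity.} Now $u$ is polynomial at $\dot\gamma_0(t)$ for all $t\ne t_0$. By Proposition~\ref{pr_A}, it is fiber analytic at $\dot\gamma_0(t_0)$. Choose coordinates $(t,y)$ centered at $\gamma_0(t_0)$, in which $\gamma_0$ is the $t$-axis. For some $l>0$, $u$ is fiber holomorphic in $\{|t|,|y|,|q|<2l\}$.

\emph{Step 3: unique continuation.} Let $\mathcal P$ be the interior of the set of $x$ in this box for which $u(x,\cdot)$ is a polynomial. It contains $\{t=\pm l,\ |y|\le2\sigma\}$ for some $0<\sigma<l/2$. Take a geodesic in $B$ so close to $\gamma_0$ that it is a graph $y=Y(t)$, with $|Y|,|Y'|<\sigma$ for $|t|\le l$. This graph lies in $\mathcal P$, by analytic continuation in the fibers.

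Let $R>0$ be the largest radius for which the tube $\{|t|\le l,\ |y-Y(t)|<R\}$ lies in $\mathcal P$. If $R<\sigma$, the hypersurface $|y-Y(t)|=R$ has a point outside $\mathcal P$ with $|t|<l$. The vector $(1,Y'(t))$ is tangent to the hypersurface there, so this contradicts Proposition~\ref{pr_B}. Hence $R\ge\sigma$ and $0\in\mathcal P$. Thus $u$ is polynomial at $\dot\gamma_0(t_0)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_local}]
Extend $(M,g)$ across the boundary, and let $\rho$ be a defining function, positive inside $M$. It is strictly concave along geodesics with velocity near $(x_0,v_0)$.

We first make $f$ flat, by the standard boundary argument. Suppose that $f=\rho^jf_j$. Let chords shrink to a vector $(x,v)\in T\bo$ near $(x_0,v_0)$, and divide $If$ by the integral of $\rho^j$. This gives $f_j(x,v)=0$. Being a polynomial, $f_j$ vanishes on all of $T_x\bo$, so $f_j=(X\rho)p_j+O(\rho)$. Then $f-X(\rho^{j+1}p_j)/(j+1)$ is $O(\rho^{j+1})$, and has the same integrals over chords. The neighborhood of $x_0$ does not depend on $j$. By Borel's lemma we may assume that $f$ is flat at $\bo$ near $x_0$, and we extend it by zero.

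Let $\cA$ be a small ball about a short segment with midpoint $x_0$ and direction $v_0$. Each segment in $\cA$ meets $M$ in one of the given chords, in a point, or not at all, and the last case occurs. By Proposition~\ref{pr_main}, the primitive equals a tensor field $p$ near $(x_0,v_0)$. The primitive vanishes over points outside $M$, and hence so does $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_partial}]
Let $M_1$ be a slightly larger simple manifold, and extend $f$ by zero. Two points of $M_1$ are joined by a unique geodesic. For two points of $\bo$ it is a chord of $M$. In particular, each geodesic meets $M$ in a connected set.

If $z\notin M$ is close enough to a point $z_0\in\Gamma$, then every geodesic from $z$ which meets $M$ first does so in $\Gamma$. Otherwise a limit would be a geodesic from $z_0$ to a point of $\bo\setminus\Gamma$ which avoids the interior of $M$. Let $O$ be a small convex ball of such points $z$, with $\bar O\cap M=\emptyset$. Let $\cA$ consist of the segments from $O$ to a thin open collar of $\pa M_1$. This set is open and connected, some of its segments miss $M$, and $If=0$ on it.

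For $x$ in the interior of $M_1\setminus\bar O$, the velocities at $x$ of the geodesics coming from $O$ form a connected open cone. By Proposition~\ref{pr_main}, the primitive is given on these cones by one tensor field $p$, and $Xp=f$. The primitive vanishes for $x\notin M$. So $p=0$ outside $M$, and $p$ is flat at $\bo$.
\end{proof}

\section{The non-linear problems}\label{sec_6}

\begin{proof}[Proof of Theorem~\ref{thm_nonlinear}(a)]
Let the connections on $E$ be $\nabla$ and $\tilde\nabla=\nabla+f$. Equip $\operatorname{Hom}((E,\nabla),(E,\tilde\nabla))$ with the induced connection, so that $X\,\mathrm{Id}=f$. Let $P_t$ and $\tilde P_t$ be the parallel transports along a chord issued from $\Gamma$. Then $u=\mathrm{Id}-\tilde P_tP_t^{-1}$ solves $Xu=f$, and vanishes at both ends. Hence $If=0$ on these chords. Theorem~\ref{thm_partial} with $m=1$ gives $f=Xp$. The section $\mathrm{Id}-p$ is parallel and equals the identity on $\bo$, so it is invertible. It is the required gauge transformation.
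\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_nonlinear}(b)]
By the first variation formula, the $g_s$-ray transform of $\pa_sg_s$ vanishes on chords issued from $\Gamma$. Theorem~\ref{thm_partial} gives $\pa_sg_s=X_{g_s}p_s$, with $p_s$ flat at $\bo$. In its proof, $M_1$ and $O$ can be chosen locally independent of $s$, and $p_s$ equals the primitive on open cones. So $p_s$ is smooth in $(s,x)$. The flow $\psi_s$ of the time dependent vector field $-p_s^\sharp/2$ fixes $\bo$, and satisfies $\pa_s(\psi_s^*g_s)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_nonlinear}(c)]
Extend $\tilde g$ by $g$ to a manifold $M_1$ on which both are simple. Define $O$ and $\cA$ as above, for the metric $\tilde g$. Objects related to $\tilde g$ carry a tilde.

Differentiating the distance functions, we see that the two geodesics from $x\in\Gamma$ to $x'\in\bo$ have the same initial and final unit vectors. They also have the same length. For $\gamma\in\cA$, define a germ at $\dot\gamma(t)$ by
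\[
\Phi=\phi_t\circ\tilde\phi_{-t}.
\]
It is the identity near both ends of $\gamma$. It conjugates the flows, commutes with dilations, and preserves lengths. Let $\Psi(x,v)$ be its base point. Then $\Psi$ is homogeneous of degree $0$, and the vector $\Phi(x,v)$ is $\tilde X\Psi$. Call $\Phi$ \emph{trivial} at a point if $\Psi$ is independent of $v$ near it. In that case $\Phi=d\Psi$ and $\Psi^*g=\tilde g$.

We repeat the proof of Proposition~\ref{pr_main}, with ``trivial'' in place of ``polynomial''. Step~1 is unchanged, except that $p$ is now a local isometry $\psi$. The set where $\Phi=d\psi$ is invariant under the flow, which replaces the equation $X(u-p)=0$. It remains to supply substitutes for Propositions~\ref{pr_A} and~\ref{pr_B}.

In analytic coordinates $(t,y)$, for $x$ near $0$ and $v^0\ne0$, define
\[
H(x,v)=(\tau,y_*,v_*)\qquad\text{by}\qquad(x,v)=\phi_\tau\big((0,y_*),v_*\big).
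\]
Its components are homogeneous of degrees $-1$, $0$ and $1$, and $XH=(1,0,0)$. Also $H(0,v)=(0,0,v)$. Since $g$ is analytic, $H$ is biholomorphic near $\{(0,(1,q)):q\in K\}$, for any compact $K\subset\Cx^d$.

For Step~2, choose such coordinates at the vector $\Phi(\dot\gamma_0(t_0))$. Then $\tilde X(H\circ\Phi)$ is constant, and $H\circ\Phi$ is fiber analytic wherever $\Phi$ is trivial. By Proposition~\ref{pr_A}, its components are fiber analytic at $\dot\gamma_0(t_0)$. Hence so is $\Phi$.

For Step~3, let $\Phi$ be fiber analytic at $(x_0,v_0)$ and trivial over $\rho<0$, with $d\rho(v_0)=0$. The smooth map $x\mapsto\Psi(x,v_0)$ is an isometry on $\rho\le0$, so it is a local diffeomorphism at $x_0$. After pushing $\tilde g$ forward by it, we may assume that $\tilde g=g$ and $\Phi=\mathrm{id}$ over $\rho\le0$. Construct $(t,y)$ as in Section~\ref{sec_B}, starting from analytic coordinates. By homogeneity, $\Phi$ is fiber holomorphic in the cone described there. For $x$ near $0$, put
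\[
u=H\circ\Phi-H,\qquad f=(X-\tilde X)H .
\]
The conjugacy relation persists for complex $v$, so $\tilde Xu=f$. On $v^0=1$ this is an equation of the form \eqref{eq}, with $a$ diagonal. Here $u$ is fiber holomorphic in $\{1<|q_1|<3,\ |q'|<2\}$, $f$ is fiber holomorphic in $\{|q_1|<3,\ |q'|<2\}$, and both vanish for $t<|y|^2$.

By Proposition~\ref{pr_disc}, $u$ extends across $|q_1|\le1$, and the extension vanishes at $x=0$. So for $x$ near $0$, the formula $\Phi=H^{-1}(H+u)$ extends $\Phi$ to $\{|q_1|<2,\ |q'|<1\}$. Now $\Psi(x,\cdot)$ is holomorphic and homogeneous of degree $0$ in a conic neighborhood of $\{v'=0\}\setminus0$. As in Section~\ref{sec_B}, it is constant. Thus $\Phi$ is trivial at $(x_0,v_0)$.

We conclude that $\Phi$ is trivial along every segment in $\cA$. As in the proof of Theorem~\ref{thm_partial}, we obtain one map $\psi$ with $\psi^*g=\tilde g$, equal to the identity outside $M$. For $z\in O$ it is given by $\psi=\exp_z\circ\widetilde{\exp}_z^{\,-1}$, so it is injective. It therefore restricts to a diffeomorphism of $M$ fixing $\bo$.
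\end{proof}

\begin{remark}\label{rem_end}
The analyticity of $g$ in (c) is used only to construct the holomorphic charts $H$. For two smooth metrics, the equation for $\Phi$ contains the Christoffel symbols of $g$ evaluated at $\Psi(x,v)$, and these need not be analytic in $v$. This is where our argument stops short of Michel's conjecture.
\end{remark}

\end{document}
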